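\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hh}{\hat{h}}
\DeclareMathOperator{\Res}{Res}

\title[Transcendental canonical heights on the line]{Transcendence and undecidability for canonical heights on the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a function field, the canonical heights attached to elliptic curves and to polynomials take rational values. We show that the canonical height attached to a rational map of $\mathbb{P}^1$ can be transcendental at a rational point. This happens over $k(t)$ for every field $k$ of characteristic $p$ that is not algebraic over $\F_p$. For one explicit map the height is expressed by a value of Jacobi's theta function, and for another the heights of rational points generate a field of infinite transcendence degree. We then prove that a single rational function of one variable can simulate any two-counter machine. As a consequence, there is a map for which no algorithm decides whether a point has rational canonical height, whether two points have the same canonical height, or whether a fixed prime divides some term of an orbit.
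\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field, let $K=k(t)$, and let $h(a)$ denote the degree of a rational function $a\in K$. To a map $\phi\in K(z)$ of degree $d\geq2$, with iterates $\phi^n$, Call and Silverman \cite{CS} attach the \emph{canonical height}
\[\hh_\phi(a):=\lim_{n\to\infty}\frac{h(\phi^n(a))}{d^n}.\]
This is a limit of rational numbers, and in the classical cases the limit is again rational. For Latt\`es maps, this is because the N\'eron--Tate height is computed by intersection theory on an elliptic surface \cite[III.9]{Sil}. For polynomials, it is because at each place an orbit either stays bounded or eventually grows at an explicit rate. For a general rational map, it has been an open question whether $\hh_\phi(a)$ must be rational, or at least algebraic; see Chatzidakis and Hrushovski \cite{CH} and DeMarco and Ghioca \cite{DG}.

Most of the work on this question is in characteristic zero. DeMarco and Ghioca \cite{DG} showed that \emph{local} canonical heights can be irrational at points of a completion of $K$, but this does not produce a point that is algebraic over $K$. In the opposite direction, DeMarco and Mavraki \cite{DM} proved, for function fields of curves over number fields, that the local height is rational at every point of the non-archimedean Fatou set.

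In this paper, we show that global canonical heights on $\mathbb{P}^1$ can be transcendental. Throughout, $k$ has characteristic $p>0$ and contains an element $s$ that is transcendental over $\F_p$. The prime $p$ is arbitrary, and $k$ may be algebraically closed.

\begin{theorem}\label{thm:theta}
Let
\[\phi(z)=s^{-p}\cdot\frac{z(z-1)^{p+5}+t^3(z-1)^p\big(1+s^2(z-1)\big)}{(z-1)^{p+5}+t^{p+3}},\]
and let $\Delta\in k[t]$ be the prime-to-$t$ part of the resultant of the numerator and denominator. If $N>\deg\Delta+p+3$ and $a=1+st+t^N/\Delta$, then
\[\hh_\phi(a)=N-\frac{p+3}{p+6}\,\sum_{j=0}^{\infty}\frac{1}{(p+6)^{j^2}}.\]
In particular, $\hh_\phi(a)$ is transcendental.
\end{theorem}

A small change in the map produces infinitely many independent values.

\begin{theorem}\label{thm:indep}
Let
\[\phi(z)=s^{-p}\cdot\frac{z(z-1)^{p+5}+t^2(z-1)^p\big(t+(z-1)^2\big)}{(z-1)^{p+5}+t^{p+3}}.\]
Then the numbers $\hh_\phi(a)$, for $a\in K$, generate a field of infinite transcendence degree over $\Q$.
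\end{theorem}

Since $|\hh_\phi-h|$ is effectively bounded, a canonical height can be computed to any desired accuracy. One might also hope to determine it exactly, as one can on an elliptic surface. Our last theorem rules this out.

\begin{theorem}\label{thm:undec}
Let $k=\F_p(s)$. There is a map $\phi\in K(z)$ of degree at least $2$ for which each of the following problems is undecidable:
\begin{enumerate}
\item[\textup{(1)}] given $a\in K$, decide whether $\hh_\phi(a)$ is rational;
\item[\textup{(2)}] given $a,a'\in K$, decide whether $\hh_\phi(a)=\hh_\phi(a')$;
\item[\textup{(3)}] given $a\in K$, decide whether $\phi^n(a)$ vanishes at $t=0$ for some $n\geq0$.
\end{enumerate}
Problem \textup{(1)} remains undecidable when $\hh_\phi(a)$ is known in advance to be either rational or transcendental.
\end{theorem}

\begin{rmk}
Passing to a finite extension of $K$ multiplies heights by a positive rational number. Hence transcendental heights occur over every function field in one variable over $k$. We do not settle the transcendence question when $k$ has characteristic zero or is algebraic over $\F_p$.
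\end{rmk}

The examples rest on the following mechanism. We store an integer $e$ as a Taylor coefficient $s^e$ of a point at $t=0$. The map reads $e$ by moving this coefficient into the constant term and then dividing repeatedly by a fixed power of $s$ until the constant term is $1$. The height records how long this takes. Moving a coefficient forward costs $t$-adic precision, so ordinarily the process cannot be repeated forever. In characteristic $p$ the precision can be recovered, because an element known modulo $t^r$ has a $p$th power known modulo $t^{pr}$.

Several ingredients have precedents. The contraction caused by wild ramification was used by Benedetto \cite{Ben1} to construct wandering domains, and he showed in \cite{Ben2} how restricted such domains are over discretely valued fields of residue characteristic zero. Bell, Diller and Jonsson \cite{BDJ} obtained a transcendental dynamical degree on $\mathbb{P}^2$ by applying Diophantine approximation to an aperiodic pattern of degree drops. The simulation of machines by piecewise defined maps goes back to \cite{Moore,KCG}. Finally, Bell \cite{Bell} has recently proved the undecidability of a different question about a single algebraic map, which generalizes the dynamical Mordell--Lang problem.

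\section{Degree cancellation and transcendental heights}

In this section, we express $\hh_\phi(a)$ in terms of the behavior of the orbit at $t=0$, and we then prove Theorems \ref{thm:theta} and \ref{thm:indep}. Let $v$ be the order of vanishing at $t=0$, and let $\cO=\{x\in K:v(x)\geq0\}$. We write $x\equiv y\pmod{t^r}$ when $v(x-y)\geq r$. The degree of a Laurent polynomial in $t$ is its largest exponent.

We say that $\phi=P/Q$ is \emph{normalized} if $P\in k[t,t^{-1}][z]$ and $Q\in k[t][z]$ are coprime in $K[z]$, have degrees $d\geq2$ and $d-1$ in $z$, and have leading coefficients in $k^*$. In this case, we write
\[\Res(P,Q)=t^r\Delta\qquad\text{with }\Delta\in k[t]\text{ and }\Delta(0)\neq0,\]
and we let $C\geq0$ be the largest degree of a coefficient of $P$ or $Q$. The starting point in the next lemma is chosen so that no cancellation occurs away from $t=0$.

\begin{lemma}\label{lem:height}
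Let $\phi=P/Q$ be normalized, let $b\in k[t]$, let $N>\deg\Delta+\max\{C,\deg b\}$, and put $a=b+t^N/\Delta$. If $\phi^n(a)\in\cO$ for all $n\geq0$, then
\[\hh_\phi(a)=N-\sum_{n=0}^\infty\frac{v\big(Q(\phi^n(a))\big)}{d^{n+1}}.\]
\end{lemma}

\begin{proof}
Write $a_n=\phi^n(a)$ and $\sigma_n=v(Q(a_n))$. We show by induction that $a_n=u_n/w_n$ for coprime $u_n,w_n\in k[t]$ satisfying
\begin{equation}\label{eq:induct}
\Delta\mid w_n\qquad\text{and}\qquad\deg u_n-\deg w_n>C.
\end{equation}
For $n=0$, take $u_0=b\Delta+t^N$ and $w_0=\Delta$, and note that $\deg u_0=N$.

Assume (\ref{eq:induct}). Since $a_n\in\cO$, we have $w_n(0)\neq0$. Put
\[U=w_n^d\,P(a_n)\in k[t,t^{-1}]\qquad\text{and}\qquad W=w_n^d\,Q(a_n)\in w_n\,k[t].\]
By the inequality in (\ref{eq:induct}), the leading terms of $P$ and $Q$ dominate at $t=\infty$. Therefore
\[\deg U=d\deg u_n\qquad\text{and}\qquad\deg W=(d-1)\deg u_n+\deg w_n.\]
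Suppose that a monic irreducible polynomial $\pi\neq t$ divides both $U$ and $W$ in $k[t,t^{-1}]$. Modulo $w_n$, the element $U$ is a non-zero constant times $u_n^d$, so $\pi\nmid w_n$. Hence $a_n$ reduces to a common root of $P$ and $Q$ modulo $\pi$. It follows that $\pi\mid\Delta$, and so $\pi\mid w_n$, a contradiction.

At $t=0$, we have $v(W)=\sigma_n$ and $v(U)=\sigma_n+v(a_{n+1})\geq\sigma_n$. Thus
\[u_{n+1}=t^{-\sigma_n}U\qquad\text{and}\qquad w_{n+1}=t^{-\sigma_n}W\]
are coprime polynomials. Moreover, $w_n\mid w_{n+1}$, and the difference of the degrees is unchanged. This completes the induction.

Finally, $h(a_n)=\deg u_n$ by (\ref{eq:induct}), so $h(a_{n+1})=d\,h(a_n)-\sigma_n$. Dividing by $d^{n+1}$ and summing gives the formula.
\end{proof}

We treat the maps in Theorems \ref{thm:theta} and \ref{thm:indep} together. Put $y=(z-1)/t$, and let $g(y)=s^2y$ in the first case and $g(y)=y^2$ in the second. Then $\phi=P/Q$, where
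\begin{equation}\label{eq:PQ}
P=s^{-p}\Big(z(z-1)^{p+5}+t^{p+3}y^p\big(1+t\,g(y)\big)\Big)\qquad\text{and}\qquad Q=(z-1)^{p+5}+t^{p+3}.
\end{equation}

\begin{lemma}\label{lem:return}
The map in \textup{(\ref{eq:PQ})} is normalized, with $d=p+6$ and $C=p+3$. Moreover, if $e\geq1$ and $z\equiv1+s^et\pmod{t^2}$, then
\begin{equation}\label{eq:count}
\phi^i(z)\equiv s^{p(e-i)}\big(1+g(s^e)\,t\big)\pmod{t^2}\qquad\text{for }1\leq i\leq e.
\end{equation}
For such $z$, we have $v(Q(z))=p+3$ and $v(Q(\phi^i(z)))=0$ for $1\leq i<e$.
\end{lemma}

\begin{proof}
For the first statement, only the coprimality needs proof. Extend $v$ to $\overline{K}$. At a root $z$ of $Q$, we have $t^2y^{p+5}=-1$, and so $-1/2<v(y)<0$. Hence $v(z)=0$ and $v(t\,g(y))>0$. It follows that
\[P(z)=s^{-p}t^{p+3}\Big(y^p\big(1+t\,g(y)\big)-z\Big)\neq0,\]
since the two terms in the outer parentheses have different valuations.

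Now let $z\in\cO$. For both choices of $g$, the polynomial $t^{p+3}y^p(1+t\,g(y))$ lies in $t^2\,k[t][z]$. Therefore,
\begin{equation}\label{eq:outside}
v(Q(z))=0\quad\text{and}\quad\phi(z)\equiv s^{-p}z\pmod{t^2}\qquad\text{if }z\not\equiv1\pmod t.
\end{equation}
On the other hand, if $z=1+ty$ with $y\in\cO$, then
\[Q(z)=t^{p+3}\big(1+t^2y^{p+5}\big)\qquad\text{and}\qquad P(z)=s^{-p}t^{p+3}\Big(t^2zy^{p+5}+y^p\big(1+t\,g(y)\big)\Big).\]
In this case, $v(Q(z))=p+3$ and $\phi(z)\equiv s^{-p}y^p(1+t\,g(y))\pmod{t^2}$.

If $z\equiv1+s^et\pmod{t^2}$, then $y\equiv s^e\pmod t$. Since the characteristic is $p$, this gives $y^p\equiv s^{pe}\pmod{t^2}$, which proves (\ref{eq:count}) for $i=1$. The remaining assertions follow from (\ref{eq:outside}), because $s^{p(e-i)}\neq1$ for $i<e$.
\end{proof}

\begin{proof}[(Proof of Theorem \ref{thm:theta})]
Here $g(s^e)=s^{e+2}$ and $a\equiv1+st\pmod{t^2}$. Applying Lemma \ref{lem:return} with $e=1,3,5,\dots$ in turn, we see that the orbit of $a$ lies in $\cO$ and that
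\[\phi^{j^2}(a)\equiv1+s^{2j+1}t\pmod{t^2}\qquad\text{for all }j\geq0.\]
Moreover, $v(Q(\phi^n(a)))$ equals $p+3$ if $n$ is a square and equals $0$ otherwise. The formula for $\hh_\phi(a)$ now follows from Lemma \ref{lem:height}.

Finally, $\sum_{j\geq0}x^{j^2}$ is transcendental for every algebraic number $x$ with $0<|x|<1$. This was deduced from Nesterenko's theorem \cite{Nes} in \cite{Ber} and \cite{DNNS}.
\end{proof}

\begin{rmk}
The congruences in Lemma \ref{lem:return} remain valid over every valued extension of $K$. Hence all iterates of $\phi$ are bounded on the disc $v(z-1-st)\geq2$, and $a$ lies in the Fatou set at $t=0$. The rationality theorem of \cite{DM} therefore does not extend to characteristic $p$.
\end{rmk}

\begin{proof}[(Proof of Theorem \ref{thm:indep})]
Here $g(s^e)=s^{2e}$. Fix $N>\deg\Delta+p+3$, and for odd $e\geq1$ put $a^{(e)}=1+s^et+t^N/\Delta$. By Lemma \ref{lem:return}, the orbit of $a^{(e)}$ lies in $\cO$. Moreover, $v(Q(\phi^n(a^{(e)})))$ equals $p+3$ if $n=e(2^j-1)$ for some $j\geq0$, and equals $0$ otherwise. Lemma \ref{lem:height} gives
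\[\hh_\phi(a^{(e)})=N-(p+3)\,d^{\,e-1}F_e(1/d),\qquad\text{where }F_e(x)=\sum_{j\geq0}x^{e2^j}.\]

We now use the following theorem from Mahler's method, due to Mahler, Kubota, and Loxton and van der Poorten; see \cite[Chapter 3]{Nis}. Suppose that $f_1,\dots,f_r\in\Q[[x]]$ converge for $|x|<1$ and satisfy $f_i(x^2)-f_i(x)\in\Q[x]$. If no non-trivial $\mathbb{C}$-linear combination of the $f_i$ is a rational function, then their values at any algebraic $x$ with $0<|x|<1$ are algebraically independent.

In our case, $F_e(x^2)-F_e(x)=-x^e$. For distinct odd $e$, the series $F_e$ have disjoint supports. Hence a non-trivial finite linear combination has infinitely many non-zero coefficients and arbitrarily long runs of zero coefficients. Its coefficients therefore satisfy no linear recurrence, and it is not rational. We conclude that the numbers $\hh_\phi(a^{(e)})$, for odd $e$, are algebraically independent.
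\end{proof}

\section{Piecewise polynomial maps and lacunary series}

In this section, we prepare two tools for the proof of Theorem \ref{thm:undec}. The first is an explicit form of non-archimedean Runge approximation, arranged so that we know the valuation of the denominator.

Let $I$ be a non-empty finite set, and choose distinct constants $c_\iota\in k$ for $\iota\in I$. We write
\[[\iota;y]:=c_\iota+ty,\]
and we split each disc $c_\iota+t\cO$ into the two pieces
\[A_\iota=\{[\iota;y]:y\in\cO,\ y\not\equiv1\ (\mathrm{mod}\ t)\}\qquad\text{and}\qquad B_\iota=\{[\iota;y]:y\equiv1\ (\mathrm{mod}\ t)\}.\]
Let $A=\bigcup_\iota A_\iota$ and $B=\bigcup_\iota B_\iota$.

\begin{lemma}\label{lem:glue}
Let $L\geq1$. For each $\iota\in I$, let $G_\iota,H_\iota\in k[t,t^{-1}][z]$ be polynomials with $G_\iota\neq z$ and $H_\iota\neq G_\iota$. Then there are a normalized map $\phi=P/Q$ and an integer $M\geq1$ such that, for all $\iota\in I$:
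\begin{enumerate}
\item[\textup{(1)}] if $z\in A_\iota$, then $\phi(z)\equiv G_\iota(z)\pmod{t^L}$ and $v(Q(z))=3M+1$;
\item[\textup{(2)}] if $z\in B_\iota$, then $\phi(z)\equiv H_\iota(z)\pmod{t^L}$ and $v(Q(z))=4M+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $C_0\geq0$ so that all coefficients of the $G_\iota$ and $H_\iota$ have valuation at least $-C_0$. Then choose $M\geq L+C_0$ so that these polynomials have degree at most $2M$ in $z$. Put
\[Q_\iota=(z-c_\iota)^{2M+1}+t^M\qquad\text{and}\qquad R_\iota=(z-c_\iota-t)^{2M+1}+t^{3M+1},\]
and define
\begin{equation}\label{eq:glue}
\phi(z)=z+\sum_{\iota\in I}\bigg((G_\iota-z)\,\frac{t^M}{Q_\iota}+(H_\iota-G_\iota)\,\frac{t^{3M+1}}{R_\iota}\bigg).
\end{equation}
Let $Q=\prod_\iota Q_\iota R_\iota$ and $P=\phi Q$. Then $Q\in k[t][z]$ and $P\in k[t,t^{-1}][z]$ are monic, and $\deg P=\deg Q+1$.

Both $M$ and $3M+1$ are prime to $2M+1$. Hence the Newton polygons at $t=0$, in the variables $z-c_\iota$ and $z-c_\iota-t$, show that $Q_\iota$ and $R_\iota$ are irreducible over $K$. These polynomials are pairwise distinct. Indeed, they determine $c_\iota$ by reduction modulo $t$, and $v(Q_\iota(c_\iota))=M$ while $v(R_\iota(c_\iota))=2M+1$. Since the numerators in (\ref{eq:glue}) are non-zero and have degree at most $2M$, none of these factors cancels. Thus $\phi$ is normalized.

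Now let $z\in c_\iota+t\cO$. If $\kappa\neq\iota$, then $Q_\kappa(z)$ and $R_\kappa(z)$ are units of $\cO$, so the terms of index $\kappa$ in (\ref{eq:glue}) have valuation at least $M-C_0\geq L$. Next,
\[v(Q_\iota(z))=M\qquad\text{and}\qquad t^M/Q_\iota(z)\equiv1\pmod{t^M}.\]
If $z\in A_\iota$, then $v(z-c_\iota-t)=1$, so that
\[v(R_\iota(z))=2M+1\qquad\text{and}\qquad t^{3M+1}/R_\iota(z)\equiv0\pmod{t^M}.\]
If $z\in B_\iota$, then $v(z-c_\iota-t)\geq2$, so that
\[v(R_\iota(z))=3M+1\qquad\text{and}\qquad t^{3M+1}/R_\iota(z)\equiv1\pmod{t^M}.\]
Substituting into (\ref{eq:glue}) proves (1) and (2).
\end{proof}

Suppose that $\phi$ is as in Lemma \ref{lem:glue}, that $a=b+t^N/\Delta$ is as in Lemma \ref{lem:height}, and that the orbit of $a$ stays in $A\cup B$. Then the two lemmas give
\begin{equation}\label{eq:heightB}
\hh_\phi(a)=N-\frac{3M+1}{d-1}-\frac Md\sum_{n\in\cN(a)}d^{-n},\qquad\text{where }\cN(a):=\{n\geq0:\phi^n(a)\in B\}.
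\end{equation}
To handle this sum, we use a standard consequence of Ridout's theorem.

\begin{lemma}\label{lem:ridout}
Let $d\geq2$ and $0\leq n_0<n_1<\cdots$ be integers with $\limsup n_{i+1}/n_i>1$. Then $\xi=\sum_id^{-n_i}$ is transcendental.
\end{lemma}

\begin{proof}
The $i$th partial sum is $r_i/d^{n_i}$ for an integer $r_i\equiv1\pmod d$. For some $\eta>0$ and infinitely many $i$, we have
\[0<\xi-r_i/d^{n_i}\leq2d^{-n_{i+1}}<d^{-(1+\eta)n_i}.\]
This is impossible if $\xi$ is rational, since the difference is then at least a positive constant times $d^{-n_i}$. If $\xi$ is an algebraic irrational, then Ridout's theorem \cite{Rid} says that $|\xi-r/d^n|<d^{-(1+\eta)n}$ holds for only finitely many reduced fractions $r/d^n$. Hence $\xi$ is transcendental.
\end{proof}

\section{Counter machines and undecidability}

In this section, we prove Theorem \ref{thm:undec}. We use two-counter machines in the following form. There is a finite set of states, one of which is the halting state. Every other state $q$ has an increment $\delta(q)\in\{-1,0,1\}$ and two successors $q^0$ and $q^1$. One step of the machine is
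\[(q;\,n_1,n_2)\longmapsto\big(q^e;\,n_2,\,n_1+\delta(q)\big),\qquad\text{where }e=\begin{cases}0&\text{if }n_1=0,\\1&\text{if }n_1\neq0.\end{cases}\]
A step with $\delta(q)=0$ and $q^0=q^1$ only exchanges the counters, and we call it idle. Using idle steps, we can carry out each of the usual instructions (increment a counter; test a counter and decrement it if it is non-zero) in a bounded, even number of steps.

Therefore, Minsky's theorem \cite[Chapter 14]{Min} provides a machine $\mathcal{M}$ and a non-halting state $q_0$ with two properties. The counters never become negative in the run from $(q_0;n,0)$ for any $n\geq0$, and the set of $n$ for which this run halts is undecidable.

The $p$th power map, which we need in order to recover precision, multiplies every stored exponent by $p$. For this reason, we store a counter as a \emph{ratio} of two exponents. We say that $\mathbf{x}=(x_0,\dots,x_5)\in\Z^6$ \emph{encodes} the pair of non-negative integers $(n_1,n_2)$ if
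\begin{equation}\label{eq:encode}
\mathbf{x}=(U_1,V_1,0,U_2,V_2,0),\qquad\text{with }U_i\geq1\text{ and }V_i=p^{n_i}U_i.
\end{equation}
For $m\geq1$, define a linear map of $\Z^6$ by
\[T_m(\mathbf{x})=\big(p(x_1-x_0),\ p(x_2-x_0),\ \dots,\ p(x_5-x_0),\ (m-p)x_0\big).\]
For $\mathbf{x}$ as in (\ref{eq:encode}), we compute that
\begin{equation}\label{eq:three}
\begin{split}
T_m\mathbf{x}&=\big(p(V_1-U_1),\ -pU_1,\ p(U_2-U_1),\ p(V_2-U_1),\ -pU_1,\ (m-p)U_1\big),\\
T_pT_m\mathbf{x}&=\big(-p^2V_1,\ p^2(U_2-V_1),\ p^2(V_2-V_1),\ -p^2V_1,\ pmU_1-p^2V_1,\ 0\big),\\
T_pT_pT_m\mathbf{x}&=\big(p^3U_2,\ p^3V_2,\ 0,\ p^2mU_1,\ p^3V_1,\ 0\big).
\end{split}
\end{equation}
In particular, the first entry of $T_m\mathbf{x}$ vanishes exactly when $n_1=0$. Moreover, if $m=p^{1-\delta}$ and $n_1+\delta\geq0$, then the last vector encodes $(n_2,n_1+\delta)$.

Accordingly, given a machine, we divide each of its steps into three \emph{stages}. A stage $\alpha$ has a multiplier $m(\alpha)$, a sign $\epsilon(\alpha)$, and successors $\alpha^0$ and $\alpha^1$, as follows. Here $q$ is a non-halting state and $e\in\{0,1\}$.
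\[
\begin{array}{c|c|c|c|c}
\alpha&m(\alpha)&\epsilon(\alpha)&\alpha^0&\alpha^1\\ \hline
(q,1)&p^{1-\delta(q)}&+1&(q,2)&(q,2)\\
(q,2)&p&+1&(q,3,0)&(q,3,1)\\
(q,3,e)&p&-1&(q^e,1)&(q^e,1)
\end{array}
\]
If $q^e$ is the halting state, then we replace $(q^e,1)$ by a special symbol $*$. The successor of a pair $(\alpha;\mathbf{x})$ is
\begin{equation}\label{eq:succ}
\big(\alpha^0;\,T_{m(\alpha)}\mathbf{x}\big)\ \text{ if }x_0=0,\qquad\text{and}\qquad\big(\alpha^1;\,T_{m(\alpha)}\mathbf{x}\big)\ \text{ if }x_0\neq0.
\end{equation}
Consider a run with non-negative counters, and start from $((q,1);\mathbf{x})$, where $q$ is its initial state and $\mathbf{x}$ encodes its initial counters. By (\ref{eq:three}), every three applications of (\ref{eq:succ}) perform one step of the run. The values of $x_0$ at the three stages of that step are
\begin{equation}\label{eq:heads}
U_1,\qquad p(V_1-U_1),\qquad-p^2V_1.
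\end{equation}
In particular, $\epsilon(\alpha)x_0\geq0$ at every stage.

Next, we store $\mathbf{x}$ in the Taylor coefficients of a point. Put
\[\gamma_0=0,\qquad\gamma_{i+1}=\gamma_i+p^{4-i}\ \ (0\leq i\leq4),\qquad\Gamma=p\gamma_5+1.\]
These exponents are chosen so that
\begin{equation}\label{eq:gamma}
p\gamma_{i+1}=p^5+\gamma_i\ \ (0\leq i\leq4)\qquad\text{and}\qquad\Gamma=p^5+\gamma_5.
\end{equation}
Define elements of $k[t]$ by
\[W(\mathbf{x})=\sum_{i=0}^5s^{x_i}t^{\gamma_i}\qquad\text{and}\qquad Y_m(\mathbf{x})=\sum_{i=0}^5s^{px_i}t^{p\gamma_i}+s^{mx_0}t^\Gamma.\]

\begin{lemma}\label{lem:frob}
Let $\mathbf{x}\in\Z^6$ and $m\geq1$. Then:
\begin{enumerate}
\item[\textup{(1)}] $s^{-px_0}\,Y_m(\mathbf{x})=1+t^{p^5}W(T_m\mathbf{x})$;
\item[\textup{(2)}] if $w\equiv W(\mathbf{x})\pmod{t^{\gamma_5+1}}$, then $w^p+t^\Gamma w^m\equiv Y_m(\mathbf{x})\pmod{t^{\Gamma+1}}$.
\end{enumerate}
\end{lemma}

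\begin{proof}
Part (1) follows by comparing terms and using (\ref{eq:gamma}). For part (2), since the characteristic is $p$, we have
\[w^p\equiv\sum_{i=0}^5s^{px_i}t^{p\gamma_i}\pmod{t^{p\gamma_5+p}},\]
and $p\gamma_5+p\geq\Gamma+1$. Moreover, $w^m\equiv s^{mx_0}\pmod t$.
\end{proof}

We can now define the map attached to a machine. Let $I$ consist of the symbol $*$ and the pairs $(\alpha,e)$, where $\alpha$ is a stage and $e\in\{0,1\}$. Put $c_*=0$, and let the other $c_\iota$ be distinct powers of $s$. For $\iota=(\alpha,e)$, write
\[z=[\iota;y],\qquad w=(y-1)/t^{p^5},\qquad\beta=\alpha^e,\]
and set
\[G_\iota(z)=\big[(\alpha,1);\ s^{-p\epsilon(\alpha)}y\big],\qquad H_\iota(z)=\begin{cases}\big[(\beta,0);\ w^p+t^\Gamma w^{m(\beta)}\big]&\text{if }\beta\neq*,\\[3pt]0&\text{if }\beta=*.\end{cases}\]
Finally, set $G_*=0$ and $H_*=t$.

All of these are elements of $k[t,t^{-1}][z]$. For $\iota\neq*$, the polynomial $G_\iota$ is linear with leading coefficient $s^{\pm p}$, while $H_\iota$ is zero or has degree at least $2$. Hence Lemma \ref{lem:glue} applies, and we let $\phi$ be the map that it gives for $L=\Gamma+2$. Note that $\phi(A_*)\subseteq A_*$. We say that $z\in K$ \emph{represents} $(\alpha;\mathbf{x})$ if
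\[z\equiv\big[(\alpha,0);\ Y_{m(\alpha)}(\mathbf{x})\big]\pmod{t^{\Gamma+2}}.\]

\begin{lemma}\label{lem:simulate}
Suppose that $z$ represents $(\alpha;\mathbf{x})$ and that $\ell:=\epsilon(\alpha)x_0\geq0$. Let $(\beta;\mathbf{x}')$ be the successor of $(\alpha;\mathbf{x})$. Then:
\begin{enumerate}
\item[\textup{(1)}] $\phi^i(z)\in A$ for $0\leq i<\ell$, and $\phi^\ell(z)\in B$; none of these points vanishes at $t=0$;
\item[\textup{(2)}] $\phi^{\ell+1}(z)$ represents $(\beta;\mathbf{x}')$ if $\beta\neq*$, and lies in $A_*$ if $\beta=*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\epsilon=\epsilon(\alpha)$ and $m=m(\alpha)$. Put $e_0=0$ and $e_i=1$ for $i\geq1$. We claim that, for $0\leq i\leq\ell$,
\[\phi^i(z)=[(\alpha,e_i);y_i]\qquad\text{with}\qquad y_i\equiv s^{-p\epsilon i}\,Y_m(\mathbf{x})\pmod{t^{\Gamma+1}}.\]
This holds for $i=0$. If it holds for $i$, then $y_i\equiv s^{p\epsilon(\ell-i)}\pmod t$. For $i<\ell$ this residue is not $1$, so $\phi^i(z)\in A_{(\alpha,e_i)}$, and Lemma \ref{lem:glue}(1) gives the claim for $i+1$. For $i=\ell$ the residue is $1$, so $\phi^\ell(z)\in B_{(\alpha,e_\ell)}$. Since $c_\iota\neq0$ for $\iota\neq*$, this proves (1).

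Now $e_\ell=0$ exactly when $x_0=0$, so $\alpha^{e_\ell}=\beta$. By Lemma \ref{lem:frob}(1) and (\ref{eq:gamma}), we have
\[(y_\ell-1)/t^{p^5}\equiv W(\mathbf{x}')\pmod{t^{\gamma_5+1}}.\]
Part (2) therefore follows from Lemma \ref{lem:glue}(2) and Lemma \ref{lem:frob}(2).
\end{proof}

\begin{proof}[(Proof of Theorem \ref{thm:undec})]
Let $\mathcal{M}'$ be a copy of $\mathcal{M}$, with initial state $q_0'$, altered so that it makes one extra idle step just before halting. Combine $\mathcal{M}$ and $\mathcal{M}'$ into one machine in which they share only the halting state, and let $\phi$ be the map attached to this machine.

Given $n\geq0$, let $\mathbf{x}=(1,p^n,0,1,1,0)$, which encodes $(n,0)$. Choose polynomials $b,b'\in k[t]$ representing $((q_0,1);\mathbf{x})$ and $((q_0',1);\mathbf{x})$. Then choose
\[N>\deg\Delta+\max\{C,\ \deg b,\ \deg b',\ \Gamma+1\},\]
and put
\[a=b+t^N/\Delta\qquad\text{and}\qquad a'=b'+t^N/\Delta.\]
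These choices can be made effectively in terms of $n$, and $a$ and $a'$ represent the same pairs as $b$ and $b'$. By Lemma \ref{lem:simulate}, the orbits of $a$ and $a'$ follow the runs of $\mathcal{M}$ and $\mathcal{M}'$ on input $n$, and they visit $B$ exactly once in each stage. Both orbits lie in $A\cup B$, so (\ref{eq:heightB}) applies to both.

Suppose first that $\mathcal{M}$ halts on input $n$. Then the orbit of $a$ enters $A_*$ and stays there. Hence some $\phi^i(a)$ vanishes at $t=0$, the set $\cN(a)$ is finite, and $\hh_\phi(a)$ is rational. Moreover, $\cN(a')$ consists of $\cN(a)$ and three more elements, which come from the extra step. Therefore $\hh_\phi(a')<\hh_\phi(a)$.

Now suppose that $\mathcal{M}$ does not halt on input $n$. Then no $\phi^i(a)$ vanishes at $t=0$. The two runs pass through the same sequence of vectors, so $\cN(a')=\cN(a)$ and $\hh_\phi(a')=\hh_\phi(a)$. We claim that this height is transcendental.

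By (\ref{eq:three}), the vector reached after $j$ steps of the machine satisfies
\[p^{3j}\leq V_i\leq p^{3j+n}\qquad\text{and}\qquad1\leq U_i\leq V_i\qquad(i=1,2).\]
By (\ref{eq:heads}) and Lemma \ref{lem:simulate}, the three stages of the next step take
\[U_1+1,\qquad p(V_1-U_1)+1,\qquad p^2V_1+1\]
iterations of $\phi$. Their sum is at most $4p^2V_1\leq4p^{3j+n+2}$, and so the first $j+1$ steps take at most $8p^{3j+n+2}$ iterations in all. Let $\nu<\nu'$ be the consecutive elements of $\cN(a)$ that come from the second and third stages of step $j+1$. Then
\[\nu'-\nu=p^2V_1+1>p^{3j+2}\geq\frac{\nu}{8p^n}.\]
Since this holds for every $j$, Lemma \ref{lem:ridout} and (\ref{eq:heightB}) show that $\hh_\phi(a)$ is transcendental, as claimed.

Thus $\hh_\phi(a)$ is rational or transcendental for every $n$, and an algorithm for any of the problems (1), (2), (3) would decide whether $\mathcal{M}$ halts on input $n$. No such algorithm exists.
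\end{proof}

\end{document}
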